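\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\me}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\CPI}{C_{\mathrm{PI}}}
\newcommand{\CLSI}{C_{\mathrm{LSI}}}
\newcommand{\Cloc}{C_{\mathrm{loc}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Mean}{E}
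\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assume}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Metastability of the random field Ising model]{The Arrhenius law for the random field Ising model via capacitary inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Glauber dynamics of the random field Ising model on the torus of side $L$ in dimension $d\ge3$. At fixed low temperature and weak disorder we prove that, almost surely, the Poincar\'e constant, the logarithmic Sobolev constant and the mixing time are $\exp((2\tau+o(1))L^{d-1})$, where $\tau$ is the quenched surface tension. The upper bound holds at every temperature and every disorder strength. At low temperature and weak disorder we further show that the dynamics reduces to a two-state chain. The sharp formulas for both constants, known for the random field Curie--Weiss model, hold in this short-range model with exponentially small relative error. The main tool is a lower bound on the capacities of an arbitrary ferromagnet in terms of static pinning probabilities.
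\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When two phases of a spin system coexist, a local dynamics started in one of them needs a very long time to find the other. The \emph{Arrhenius law} predicts that the logarithm of this time is the free energy barrier between the phases. The \emph{potential theoretic approach} \cite{BEGK01,BdH15} goes further and expresses transition times and small eigenvalues through capacities, up to a factor $1+o(1)$. Schlichting and Slowik \cite{SS19} used Maz'ya's capacitary inequality to obtain such formulas for the Poincar\'e and logarithmic Sobolev constants, with a view to spin systems at fixed temperature in growing volumes.

At fixed temperature, what is known depends on the range of the interaction.
\begin{enumerate}[label=(\roman*)]
\item For the random field Curie--Weiss model there is a complete theory \cite{BEGK01,BBI09,BBI12,SS19}. It rests on a finite-dimensional order parameter whose evolution is almost Markovian.
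\item For the Ising model without disorder in a square with free boundary, the exponential rate of the spectral gap is the surface tension \cite{Ma94,CGMS96}. Planar nucleation in a small field was analysed in \cite{SS98}. In dimension $d\ge3$ the bounds of \cite{Th89,Sc94} give the order $L^{d-1}$ of the exponent, with different constants. For dilute ferromagnets, bounds involving the surface tension were obtained in \cite{Wo12,BGW13}.
\item The \emph{random field Ising model} has no ordered phase for $d=2$ \cite{AW90}, and has one for $d\ge3$ \cite{Im85,BK88,DZ24,DLX24}. Its dynamics has been analysed under decay of correlations or strong fields \cite{EEGP,Han}. We know of no previous determination of its relaxation time in the ordered phase.
\end{enumerate}

The purpose of this paper is to carry the theory from the model in (i) to the model in (iii). We identify the barrier, show that tunnelling between the two phases is the only mode on that time scale, and deduce sharp formulas for both functional inequalities.

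\medskip\noindent\textbf{Starting ideas.}
The capacitary inequality reduces the Poincar\'e inequality to a lower bound on $\capa(A,B)$ for \emph{all} sets $A$ and $B$. In mean field models this bound comes from lumping. On a lattice there is nothing to lump, and deterministic canonical paths pay for the energy of an interface instead of its free energy.

We use random paths. Every measure on $\{-1,1\}^V$ can be sampled site by site from one sequence of uniform variables. For a ferromagnet, the logarithm of the likelihood ratio of such a sampler is submodular, realization by realization. This is a pathwise form of the transport proof of the Ahlswede--Daykin inequality \cite{AD78} due to Gozlan, Roberto, Samson and Tetali \cite{GRST}. Let $X^a$ and $X^b$ be samples from $A$ and $B$, and let $X^{c}$ be a Gibbs sample with some spins pinned. As the pins move from minus to plus, the configuration $X^a\vee(X^{c}\wedge X^b)$ moves from $X^a$ to $X^a\vee X^b$. Submodularity shows that the only price is the effective interaction between the plus pins and the minus pins. The cost of pinning itself cancels.

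For the matching lower bound we insert pins into the bottleneck configurations and meet the same static quantity. The disorder is controlled by the sign-change argument of Ding and Zhuang \cite{DZ24} and the coarse graining of \cite{Ch83,FFS84}. Cutting a configuration along well chosen sections is an idea from the Wulff construction \cite{Bo99,CP00}.

\smallskip
The rest of this section contains the setting and the results. Section~\ref{sec:FI} proves the capacity bound. Section~\ref{sec:ST} constructs the surface tension and proves the upper bound on the Poincar\'e constant. Section~\ref{sec:BN} estimates the bottleneck, and Section~\ref{sec:sharp} proves the sharp formulas. The estimates on the disorder are in the appendix.

\subsection{Setting}
A \emph{ferromagnet} on a finite graph with vertex set $V$ is a probability measure
\[
\mu(\sigma)\propto\exp\Big(\sum_{xy}J_{xy}\sigma_x\sigma_y+\sum_xg_x\sigma_x\Big),\qquad\sigma\in\{-1,1\}^V,
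\]
where the first sum is over edges, $J_{xy}\ge0$, and the fields $g_x$ are arbitrary. We write $\sigma^A$ for $\sigma$ with the signs on $A\subset V$ reversed, and $\partial A$ for the edge boundary of $A$. The \emph{Glauber dynamics} $(\sigma(t))_{t\ge0}$ flips the spin at $x$ at rate $\min\{1,\mu(\sigma^{\{x\}})/\mu(\sigma)\}$. It is reversible and attractive, and $\mathrm P_\sigma$ denotes its law when started from $\sigma$. Its Dirichlet form is
\[
\cE(f)=\sum_{\{\sigma,\sigma'\}}\min\{\mu(\sigma),\mu(\sigma')\}\,(f(\sigma)-f(\sigma'))^2,
\]
summed over the edges of the hypercube. For disjoint sets $A,B$ of configurations, $\capa(A,B)$ is the minimum of $\cE(f)$ over all $f$ with $f|_A=1$ and $f|_B=0$. We set
\[
\CPI=\sup_f\frac{\Var_\mu[f]}{\cE(f)},\qquad\CLSI=\sup_f\frac{\Ent_\mu[f^2]}{\cE(f)},\qquad b_*=\max_{\sigma,x}\ln\frac{\mu(\sigma^{\{x\}})}{\mu(\sigma)},
\]
and let $\tmix$ be the total variation mixing time with threshold $1/4$. With $\mu_*=\min_\sigma\mu(\sigma)$, one has \cite{DSC96,LP17}
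\begin{equation}\label{eq:standard}
2\CPI\le\CLSI\le\Big(2+\ln\frac1{\mu_*}\Big)\CPI,\qquad(\ln2)\,\CPI\le\tmix\le\CPI\ln\frac4{\mu_*}.
\end{equation}

\subsection{A capacity bound for ferromagnets}
For $P\subset V$, let $P^+$ and $P^-$ be the events that all spins in $P$ are plus, respectively minus.

\begin{defn}[Pinnings and sweeps]
A \emph{pinning} is a vector $\eta\in\{-1,0,1\}^V$. With $P=\{\eta=1\}$ and $M=\{\eta=-1\}$, we write $\mu[\eta]=\mu[P^+\cap M^-]$ and
\[
\kappa(\eta)=\frac{\mu[P^+]\,\mu[M^-]}{\mu[P^+\cap M^-]}.
\]
A \emph{sweep} of length $T$ and width $q\ge1$ is a sequence of pinnings $\eta_0\equiv-1,\eta_1,\dots,\eta_T\equiv1$ with the following property. For each $t\ge1$ there is a set $Q_t$ of at most $q$ sites such that $\eta_{t-1}=\eta_t$ outside $Q_t$, and $\eta_t\ne0$ on the outer vertex boundary of $Q_t$.
\end{defn}

\begin{thm}\label{thm:sweep}
For every ferromagnet, every sweep and all disjoint nonempty sets $A,B$ of configurations,
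\[
\mu[A]\,\mu[B]\le2^{11}T^4q\,(2\me^{b_*})^q\,\max_t\kappa(\eta_t)\,\capa(A,B).
\]
In particular, $\CPI\le2^{14}T^4q\,(2\me^{b_*})^q\max_t\kappa(\eta_t)$.
\end{thm}

\begin{rem}
If every site is pinned, then $\ln\kappa(\eta)\le4\sum_{xy\in\partial P}J_{xy}$, and one recovers the cutwidth bound of \cite{BKMP05} up to the prefactor. Leaving sites unpinned replaces the energy of the cut by a free energy.
\end{rem}

\subsection{Random field Ising model}
Let $d\ge3$, $\T=(\Z/L\Z)^d$ and $N=L^d$. We identify $\T$ with $\{0,\dots,L-1\}^d$. For $\beta>0$ and $\eps\ge0$ the model is
\[
\mu(\sigma)=\mu_h(\sigma)=\frac{w_h(\sigma)}{Z(h)},\qquad w_h(\sigma)=\exp\Big(\beta\sum_{xy}\sigma_x\sigma_y+\beta\eps\sum_xh_x\sigma_x\Big).
\]

\begin{assume}\label{ass:h}
Under $\PP$ the variables $(h_x)_{x\in\Z^d}$ are i.i.d.\ and symmetric, and $\EE[\me^{th_x}]\le\me^{t^2/2}$ for all real $t$.
\end{assume}

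This covers the standard Gaussian law and every symmetric law on $[-1,1]$. It is in force throughout.

Let $B_\ell=\{1,\dots,\ell-1\}^{d-1}\times\{1-\ell,\dots,\ell\}$. Let $Z^+_{B_\ell}$ be the partition function in $B_\ell$ with plus boundary condition, and $Z^{\mathrm{Dob}}_{B_\ell}$ the one with the Dobrushin boundary condition, which is plus for $x_d\ge1$ and minus for $x_d\le0$. The \emph{quenched surface tension} is
\begin{equation}\label{eq:tau}
\tau=\tau(\beta,\eps)=\lim_{\ell\to\infty}\frac{\phi_\ell}{\ell^{d-1}},\qquad\phi_\ell=\EE\big[\ln Z^+_{B_\ell}-\ln Z^{\mathrm{Dob}}_{B_\ell}\big].
\end{equation}
By Lemma~\ref{lem:tile}, the limit exists and lies in $[0,2\beta]$.

\begin{thm}[Arrhenius law]\label{thm:main}
Let $d\ge3$.
\begin{enumerate}[label=(\roman*)]
\item For all $\beta>0$ and $\eps\ge0$, almost surely $\limsup_{L\to\infty}L^{1-d}\ln\CPI\le2\tau$. The same holds for $\CLSI$ and $\tmix$.
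\item There are $\beta_0<\infty$ and $\eps_0>0$, depending only on $d$, such that for $\beta\ge\beta_0$ and $\eps\le\eps_0$ we have $\tau\ge1.95\beta$ and, almost surely,
\[
\lim_{L\to\infty}\frac{\ln\CPI}{L^{d-1}}=\lim_{L\to\infty}\frac{\ln\CLSI}{L^{d-1}}=\lim_{L\to\infty}\frac{\ln\tmix}{L^{d-1}}=2\tau.
\]
\end{enumerate}
\end{thm}

The factor $2$ counts the two interfaces that bound a slab on the torus. The next result goes beyond logarithmic equivalence. Let $m(\sigma)=N^{-1}\sum_x\sigma_x$ and
\[
\cS_+=\{m\ge0\},\qquad\cS_-=\{m<0\},\qquad\pi_\pm=\mu[\cS_\pm],\qquad\nu_\pm=\mu[\,\cdot\,|\,\cS_\pm].
\]
Put $\varrho=\exp(-\beta L^{d-1}/10)$ and $t_0=\exp(3.5\beta L^{d-1})$, and define the \emph{metastable sets}
\[
\cM_\pm=\big\{\sigma:\mathrm P_\sigma[\sigma(t_0)\in\cS_\pm]\ge1-\varrho\big\}.
\]
We write $\Lambda(a,b)=(a-b)/\ln(a/b)$ for the logarithmic mean, with $\Lambda(a,a)=a$.

\begin{thm}[Sharp asymptotics]\label{thm:sharp}
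Let $\beta\ge\beta_0$ and $\eps\le\eps_0$. Almost surely, for all large $L$, we have $t_0\le\varrho^3\CPI$ and the following holds.
\begin{enumerate}[label=(\roman*)]
\item Started from a constant configuration, the dynamics satisfies, for all $t\ge t_0$,
\[
\Big\|\mathrm P_{\pm\one}[\sigma(t)\in\cdot\,]-\me^{-t/\CPI}\nu_\pm-\big(1-\me^{-t/\CPI}\big)\mu\Big\|_{\mathrm{TV}}\le\varrho.
\]
\item We have $\pm\one\in\cM_\pm$, $\nu_\pm[\cM_\pm]\ge1-\varrho$ and
\begin{equation}\label{eq:sharp}
\CPI=\frac{\pi_+\pi_-}{\capa(\cM_+,\cM_-)}\big(1+O(\varrho)\big),\qquad\CLSI=\frac{\CPI}{\Lambda(\pi_+,\pi_-)}\big(1+O(\varrho)\big).
\end{equation}
\end{enumerate}
\end{thm}

The formulas \eqref{eq:sharp} are the short-range counterparts of \cite[Theorem~1.24]{SS19}. The random field makes the two weights very unequal, and this separates the two constants.

\begin{cor}\label{cor:ratio}
Let $h$ be standard Gaussian, $\beta\ge\beta_0$ and $0<\eps\le\eps_0$. Then $L^{-d/2}\CLSI/\CPI$ and its reciprocal are tight as $L\to\infty$.
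\end{cor}

\begin{rem}
We prove the lower bound only for $\beta\ge\beta_0$ and $\eps\le\eps_0$, the regime of \cite{BK88,DZ24}, and not in the whole ordered phase. The capacity in \eqref{eq:sharp} is evaluated up to a factor $\exp(o(L^{d-1}))$ only. We do not verify the hypotheses of \cite{SS19}; their role is taken by Proposition~\ref{prop:local}.
\end{rem}

Below, $C$ and $c$ are positive constants that depend only on $d$. The symbols $O$ and $o$ refer to $L\to\infty$ with all other parameters fixed.

\section{Functional inequalities}\label{sec:FI}

In this section $\mu$ is an arbitrary ferromagnet. We use the following consequence of the capacitary inequality.

\begin{prop}[{\cite[Corollary~2.10]{SS19}}]\label{prop:mazya}
Let $\nu$ be a probability measure on the state space. Suppose that $\nu[A]\le C_0\capa(A,B)$ for all disjoint $A,B$ with $\nu[A]\le\frac12\le\nu[B]$. Then $\Var_\nu[f]\le4C_0\,\cE(f)$ for all $f$.
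\end{prop}

Cheeger's inequality would double the exponent, so it cannot replace this criterion.

\subsection{Sequential samplers}
Fix an order on $V$. Let $(\xi_x)_{x\in V}$ be independent and uniform on $[0,1)$, with law $\bP$. A \emph{sampler} is a family $p=(p_x)_{x\in V}$ in which $p_x\in[0,1]$ is a measurable function of $(\xi_y)_{y<x}$. Its \emph{output} $X^p$ has $X^p_x=1$ if $\xi_x<p_x$, and $X^p_x=-1$ otherwise. Its \emph{likelihood ratio} is
\[
R(p)=\frac1{\mu(X^p)}\prod_x\ell(\xi_x,p_x),\qquad\ell(\xi,t)=t\,\one_{\xi<t}+(1-t)\,\one_{\xi\ge t}.
\]
The sitewise maximum $p\vee p'$ and minimum $p\wedge p'$ are samplers, with outputs $X^p\vee X^{p'}$ and $X^p\wedge X^{p'}$.

The \emph{canonical sampler} of a nonempty event $A$ takes for $p_x$ the probability of $\sigma_x=1$ under $\mu[\,\cdot\,|A]$, given that $\sigma_y=X^p_y$ for all $y<x$. Its output has law $\mu[\,\cdot\,|A]$, and $R(p)=1/\mu[A]$.

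\begin{lem}\label{lem:sampler}
Let $p$ and $p'$ be samplers.
\begin{enumerate}[label=(\roman*)]
\item $\bE[g(X^p)/R(p)]\le\Mean_\mu[g]$ for every $g\ge0$.
\item $R(p\vee p')\,R(p\wedge p')\le R(p)\,R(p')$.
\item Let $S\subset V$. Let $r$ equal $p'$ on $S$ and $p$ off $S$, and let $r'$ equal $p$ on $S$ and $p'$ off $S$. Then
\[
R(r)R(r')=R(p)R(p')\exp\Big(\sum_{xy\in\partial S}J_{xy}\big(X^p_x-X^{p'}_x\big)\big(X^p_y-X^{p'}_y\big)\Big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\sigma$. Given $(\xi_y)_{y<x}$, the variable $\one_{X^p_x=\sigma_x}/\ell(\xi_x,p_x)$ has expectation $1$ or $0$. Integrating from the last site to the first gives $\bE[\one_{X^p=\sigma}/R(p)]\le\mu(\sigma)$, which is (i).

In (ii) and (iii), the unordered pair $\{p_x,p'_x\}$ is preserved at each site, so the factors $\ell$ cancel. Then (ii) is the inequality $\mu(\sigma\vee\sigma')\mu(\sigma\wedge\sigma')\ge\mu(\sigma)\mu(\sigma')$. In (iii), all terms of the Hamiltonian cancel except those on $\partial S$.
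\end{proof}

Part (i) will be used in two ways. For $y>0$ and $g\ge0$, $g\not\equiv0$,
\begin{gather}
\bE\big[g(X^p)\,\one_{R(p)\le y}\big]\le y\Mean_\mu[g],\label{eq:upper}\\
\bP\Big[R(p)<\frac{g(X^p)}{y\Mean_\mu[g]}\Big]\le\frac1y.\label{eq:lower}
\end{gather}

\subsection{Capacities and sweeps}
For $Q\subset V$, let $\osc_Qf(\sigma)$ be the maximum of $|f(\sigma')-f(\sigma)|$ over all $\sigma'$ that agree with $\sigma$ outside $Q$. If $|Q|\le q$, then
\begin{equation}\label{eq:osc}
\Mean_\mu\big[(\osc_Qf)^2\big]\le q\,(2\me^{b_*})^q\,\cE(f).
\end{equation}
Indeed, these $\sigma'$ form a subcube with at most $2^q$ points, on which $\mu$ varies by a factor of at most $\me^{b_*q}$. Moreover, $(\osc_Qf)^2$ is at most $q$ times the sum of the squared increments of $f$ over the edges of the subcube.

\begin{proof}[Proof of Theorem~\ref{thm:sweep}]
Let $a$ and $b$ be the canonical samplers of $A$ and $B$. Let $c_t$ be the canonical sampler of $P_t^+\cap M_t^-$, where $P_t$ and $M_t$ belong to $\eta_t$. Put
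\[
u_t=a\vee(c_t\wedge b),\qquad v_t=b\vee(c_t\wedge a).
\]
Since $c_0\equiv0$ and $c_T\equiv1$, we have $u_0=a$, $v_0=b$ and $u_T=v_T=a\vee b$.

By the Markov property, the measures pinned by $\eta_{t-1}$ and by $\eta_t$ are both products over $Q_t$ and its complement, with the same factor on the complement. Hence $c_{t-1}=c_t$ outside $Q_t$, and the same is true for $u$ and $v$. If $f|_A=1$ and $f|_B=0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:path}
1\le2T\sum_{t=1}^T\Big(\big(\osc_{Q_t}f(X^{u_t})\big)^2+\big(\osc_{Q_t}f(X^{v_t})\big)^2\Big).
\end{equation}

Two applications of Lemma~\ref{lem:sampler}~(ii) yield
\[
R(u_t)\le\frac{R(a)\,R(b)\,R(c_t)}{R(c_t\vee b)\,R(a\wedge c_t\wedge b)}.
\]
The output of $c_t\vee b$ lies in $P_t^+$, and that of $a\wedge c_t\wedge b$ lies in $M_t^-$. We apply \eqref{eq:lower} to the indicators of these events with $y=16T$, and argue in the same way for $v_t$. This excludes at most $4T$ events of probability at most $1/y$ each. So, with probability at least $\frac12$,
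\[
\max\{R(u_t),R(v_t)\}\le y':=\frac{(16T)^2\max_t\kappa(\eta_t)}{\mu[A]\,\mu[B]}\qquad\text{for all }1\le t\le T.
\]
Integrate \eqref{eq:path} over this event. By \eqref{eq:upper} and \eqref{eq:osc}, we obtain $\frac12\le4T^2y'q(2\me^{b_*})^q\cE(f)$. This is the capacity bound. The bound on $\CPI$ follows from Proposition~\ref{prop:mazya}.
\end{proof}

\section{Surface tension and the upper bound}\label{sec:ST}

In this section $\beta$ and $\eps$ are arbitrary. We call a function of $h$ \emph{$a$-Lipschitz} if it is $a$-Lipschitz in each coordinate. The logarithm of any sum of weights $w_h(\sigma)$ is $\beta\eps$-Lipschitz. By Lemma~\ref{lem:conc} and the Borel--Cantelli lemma, polynomially many $O(1)$-Lipschitz functions $F$ of $(h_x)_{x\in\T}$ satisfy, almost surely and uniformly,
\begin{equation}\label{eq:selfav}
|F-\EE F|=O(L^{d/2}\ln L)=o(L^{d-1}).
\end{equation}
Also, almost surely $\max_{x\in\T}|h_x|\le\ln L$ for large $L$. Hence $b_*=O(\ln L)$ and $\ln(1/\mu_*)=O(N\ln L)$.

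\subsection{The free energy of a pinning}
Consider the model on any finite graph of degree at most $2d$. For a pinning $\eta$ with support $G=P\cup M$, define
\[
\Phi(\eta)=\EE\Big[\ln\frac{\mu[G^+]}{\mu[\eta]}\Big].
\]
The symmetry of $h$ gives $\Phi(-\eta)=\Phi(\eta)$. The probability that $\sigma_x=1$, given all other spins, depends on those spins by a factor of at most $\me^{8d\beta}$, whatever the value of $h_x$. Therefore
\begin{equation}\label{eq:energy}
\frac{\mu[\sigma_x=\pm1\,|\,E]}{\mu[\sigma_x=\pm1\,|\,E']}\le\me^{8d\beta}\qquad\text{for nonempty events $E,E'$ that do not depend on $\sigma_x$.}
\end{equation}

\begin{lem}\label{lem:Phi}
\begin{enumerate}[label=(\roman*)]
\item If $\eta'$ arises from $\eta$ by pinning $k$ further sites, then $\Phi(\eta)\le\Phi(\eta')\le\Phi(\eta)+8d\beta k$. In particular, $\Phi\ge0$.
\item With the sum taken over the components $D$ of the unpinned set,
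\[
\Phi(\eta)=\sum_D\EE\big[\ln Z_D^+-\ln Z_D^\eta\big]+2\beta\,\#\{\text{edges joining $P$ to $M$}\}.
\]
\item $\EE[\ln\kappa(\eta)]\le\Phi(\eta)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i) we may add one pin, at a site $x$, and by symmetry we may assume that it is plus. The increment is $\EE\ln(\mu[\sigma_x=1|G^+]/\mu[\sigma_x=1|\eta])$. It is nonnegative by the FKG inequality and at most $8d\beta$ by \eqref{eq:energy}.

Part (ii) holds because both partition functions factorize and the fields on $G$ have mean zero.

For (iii), note that $\EE\ln\mu[M^-]=\EE\ln\mu[M^+]$, and that $\mu[P^+]\mu[M^+]\le\mu[G^+]$ by FKG.
\end{proof}

Let $\ell\ge3$. A \emph{cell} is a pinning of a cylinder $(\Z/\ell\Z)^{d-1}\times\{0,\dots,k\}$ that is $-1$ on the bottom face, $+1$ on the top face, and nonzero on the walls $\{x_i=0\}$, $i<d$. The values on the walls are arbitrary. The following lemma is a random field version of the subadditivity argument of \cite{MMR92}.

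\begin{lem}\label{lem:tile}
The limit \eqref{eq:tau} exists, $0\le\tau\le2\beta$, and every cell $\eta$ satisfies $\Phi(\eta)\ge\tau\ell^{d-1}$.
\end{lem}

\begin{proof}
Extend a cell $\eta$ to $\Z^d$, periodically in the horizontal directions, by $+1$ above it and by $-1$ below it. For large $r$, use this pinning on the sites of $B_r$ with $\ell\le x_i\le\ell(\lfloor r/\ell\rfloor-1)$ for all $i<d$. Pin the other sites of $B_r$ to the Dobrushin values. By Lemma~\ref{lem:Phi}~(i) and (ii),
\[
\phi_r\le(r/\ell)^{d-1}\Phi(\eta)+O(r^{d-2})\qquad\text{as }r\to\infty.
\]
Hence $\limsup_r\phi_r/r^{d-1}\le\Phi(\eta)/\ell^{d-1}$.

The cell whose unpinned set is a translate of $B_\ell$, with Dobrushin values on the walls, has $\Phi\le\phi_\ell+2d\beta\ell^{d-2}$. So the upper limit is at most the lower limit. A completely pinned cell with a flat interface gives $\tau\le2\beta$.
\end{proof}

We write $\Pi_i(z)=\{x\in\T:x_i=z\}$ and $\Pi(z)=\Pi_d(z)$.

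\begin{cor}\label{cor:frame}
Let $\zeta$ be a pinning of $\T$ with support $\Pi(z_+)\cup\Pi(z_-)\cup\bigcup_{i<d}\Pi_i(w_i)$, and suppose that $\zeta=\pm1$ on $\Pi(z_\pm)$. Then $\Phi(\zeta)\ge2\tau L^{d-1}$.
\end{cor}

\begin{proof}
The hyperplanes $\Pi(z_\pm)$ cut $\zeta$ into a cell and the negative of a cell, both with $\ell=L$. By Lemma~\ref{lem:Phi}~(ii), their contributions add up.
\end{proof}

\subsection{Poincar\'e inequality}
\begin{proof}[Proof of Theorem~\ref{thm:main}~(i)]
Fix $\ell\ge3$. Let $W$ be the set of $x\in\T$ such that $\ell$ divides $x_i$ for some $i<d$. The components of $\T\setminus W$ are vertical \emph{tubes}, each with at most $\ell^{d-1}L$ sites.

Cut $\T$ into horizontal layers of thickness between $3\ell$ and $6\ell$. Each layer is a union of vertical segments. Order the segments layer by layer, and lexicographically within a layer. Let $S_j$ be the union of the first $j$ segments.

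Our sweep has three stages. First, starting from $\eta\equiv-1$, we unpin the tubes one at a time. Second, for $j=1,2,\dots$, we pin $W\cap S_j$ to plus and $W\setminus S_j$ to minus. Third, we pin the tubes to plus one at a time. For $Q_t$ we take a tube, or a segment together with the tubes that meet or touch it. Thus $T\le3N$ and $q=O(L)$, and the prefactor in Theorem~\ref{thm:sweep} is $\exp(O(L\ln L))=\exp(o(L^{d-1}))$. In the first and third stage, $M$ or $P$ is the whole support, so $\kappa=1$.

Let $\eta$ be a pinning of the second stage. On each vertical line, $S_j$ is empty, or everything, or an arc such that both the arc and its complement have length at least $3\ell$. Call a tube \emph{regular} if its cross-section has side $\ell-1$ in every direction and this set of heights is the same on all lines in or next to the tube. Only $O(L^{d-2})$ lines lie in irregular tubes.

In each regular tube with a proper arc, place a translate of $B_\ell$ around each of the two ends of the arc. Pin every site outside these boxes, to plus on $S_j$ and to minus off $S_j$. This pinning extends $\eta$. Each box carries the Dobrushin condition or its negative. The edges of $\partial S_j$ that touch no box number at most $2dL^{d-1}/\ell+O(L^{d-2})$. By Lemma~\ref{lem:Phi},
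\[
\EE[\ln\kappa(\eta)]\le\Phi(\eta)\le2\,(L/\ell)^{d-1}\phi_\ell+4d\beta L^{d-1}/\ell+O(L^{d-2}).
\]
The functions $\ln\kappa(\eta)$ are $4\beta\eps$-Lipschitz. So \eqref{eq:selfav} and Theorem~\ref{thm:sweep} give, almost surely,
\[
\limsup_{L\to\infty}L^{1-d}\ln\CPI\le2\phi_\ell/\ell^{d-1}+4d\beta/\ell.
\]
Now let $\ell\to\infty$. The statements on $\CLSI$ and $\tmix$ follow from \eqref{eq:standard}.
\end{proof}

\section{The bottleneck}\label{sec:BN}

Every transition between $\cS_+$ and $\cS_-$ takes place inside $\cN=\{|m|\le2/N\}$. Hence
\begin{equation}\label{eq:test}
\cE(\one_{\cS_+})\le N\mu[\cN]\qquad\text{and}\qquad\CPI\ge\frac{\pi_+\pi_-}{N\mu[\cN]}.
\end{equation}
The aim of this section is the following estimate.

\begin{prop}\label{prop:bottleneck}
For $\beta\ge\beta_0$ and $\eps\le\eps_0$, almost surely $\limsup_{L\to\infty}L^{1-d}\ln\mu[\cN]\le-2\tau$.
\end{prop}

We use a constant $\theta\in(0,\frac1{100}]$ that depends only on $d$ and is fixed in Lemma~\ref{lem:surgery}. We put $\delta=\theta/10$. Then $\beta_0$ is chosen large and $\eps_0$ small, depending on $\theta$. From now on $\beta\ge\beta_0$, $\eps\le\eps_0$, and $L$ is large.

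\subsection{A priori estimates}
Let $K=\lfloor\sqrt L\rfloor$. Distances and diameters refer to the $\ell^\infty$ metric. The \emph{clusters} of $\sigma$ are the nearest-neighbour components of $\{\sigma=1\}$ and of $\{\sigma=-1\}$. Let $\partial\sigma$ be the set of edges with unequal spins. Two edges are \emph{linked} if they lie on a common unit square, and the linked components of $\partial\sigma$ are the \emph{contours}. A cluster or a contour is \emph{large} if its sites, respectively its endpoints, have diameter greater than $K$. Otherwise it is \emph{small}.

A contour contains an even number of edges of every unit square. If its diameter is less than $L/4$, we can lift it to $\Z^d$ and obtain the following.
\begin{enumerate}[label=(F)]
\item Such a contour equals $\partial I$ for a set $I$ that lies in the smallest box containing its endpoints.
\end{enumerate}

We call $\sigma$ \emph{coarse} if all its clusters are large, and we call a set $A$ coarse if $2\cdot\one_A-1$ is. By (F), all contours of a coarse configuration are large.

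Given $\sigma$, flip small clusters one at a time, according to a fixed rule, until none is left. Each flip deletes the boundary of that cluster from the set of unequal edges and changes no other edge. The result $s=s(\sigma)$ is coarse and satisfies $\partial s\subset\partial\sigma$. Moreover,
\begin{equation}\label{eq:label}
\sigma_x\ne s_x\quad\Longrightarrow\quad x\in I\text{ for a set $I$ of diameter at most $K$ with }\partial I\subset\partial\sigma\setminus\partial s.
\end{equation}

Let $\Sigma$ be a union of coordinate hyperplanes. Let $\Gamma_\Sigma(\sigma)$ be the union of those contours that are large or have an endpoint in $\Sigma$. Then $\partial s\subset\Gamma_\Sigma(\sigma)$. The number of possible values of $\Gamma_\Sigma$ with $j$ edges is at most
\begin{equation}\label{eq:count}
\exp\big(C(j+|\Sigma|)\big).
\end{equation}
To see this, choose one root edge in each contour. There are at most $2^{2d|\Sigma|}$ choices for the roots that touch $\Sigma$, and at most $(dN+1)^{j/K}$ for the roots of large contours. Given the roots, there are at most $\me^{Cj}$ ways to complete the contours. The bound also holds for $\Sigma=\emptyset$.

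\begin{lem}[Peierls estimate]\label{lem:peierls}
Almost surely for large $L$, every union $\Sigma$ of $k\ge1$ coordinate hyperplanes satisfies
\[
\Mean_\mu\big[\exp\big((2-\delta)\beta|\Gamma_\Sigma|\big)\big]\le\exp\big(\delta\beta kL^{d-1}\big).
\]
\end{lem}

\begin{proof}
Let $\Gamma$ be a possible value of $\Gamma_\Sigma$. The omitted contours are small, so (F) shows that $\Gamma=\partial A$ for some set $A$. This set belongs to the class $\cA_n$ of the appendix, with $n=2|\Gamma|+|\Sigma|$.

Following \cite{DZ24}, we flip both $\sigma$ and $h$ on $A$. If $\Gamma\subset\partial\sigma$, then $w_h(\sigma)=\me^{-2\beta|\Gamma|}w_{h^A}(\sigma^A)$. Lemma~\ref{lem:chain}, applied to $\ln Z$, gives
\[
\mu[\Gamma_\Sigma=\Gamma]\le\me^{-2\beta|\Gamma|}\frac{Z(h^A)}{Z(h)}\le\exp\big(-2\beta|\Gamma|+C\beta\eps(|\Gamma|+|\Sigma|)\big).
\]
By \eqref{eq:count}, the expectation is at most $\sum_{j\ge0}\exp(-\delta\beta j+C(1+\beta\eps)(j+kL^{d-1}))$. The claim follows once $C(1+\beta\eps)\le\delta\beta/2$.
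\end{proof}

We regard $s$ as a function on the product space $\T$ with the uniform measure. Let $s=\sum_{S\subset\{1,\dots,d\}}s^{(S)}$ be its orthogonal Hoeffding decomposition. A coordinate line on which $s$ is not constant contains at least two edges of $\partial s$, and the variance of $s$ on any line is at most $1$. Therefore
\begin{equation}\label{eq:ES}
1-m(s)^2=\sum_{S\ne\emptyset}\|s^{(S)}\|_2^2\le\sum_S|S|\,\|s^{(S)}\|_2^2\le\frac{|\partial s|}{2L^{d-1}}.
\end{equation}

\begin{lem}\label{lem:rough}
Almost surely for large $L$,
\begin{gather}
\mu\big[|\partial s|>(2+\theta)L^{d-1}\ \text{ or }\ |\{\sigma\ne s\}|>\theta N\big]\le\me^{-4\beta L^{d-1}},\label{eq:rough1}\\
\mu[\cN]\le\me^{-3.9\beta L^{d-1}},\qquad\mu\big[|m|\le0.9\big]\le\me^{-\beta L^{d-1}/2},\label{eq:rough2}\\
\pi_\pm\ge\exp\big(-O(L^{d/2}\ln L)\big).\label{eq:weights}
\end{gather}
\end{lem}

\begin{proof}
Lemma~\ref{lem:peierls} with $k=1$ gives, for $u>0$,
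\begin{equation}\label{eq:area}
\mu\big[|\partial s|\ge uL^{d-1}\big]\le\exp\big(-((2-\delta)u-\delta)\beta L^{d-1}\big).
\end{equation}

Next, let $\Sigma$ consist of horizontal hyperplanes at mutual distance greater than $2K+4$. We claim that
\[
|\{x\in\Sigma:\sigma_x\ne s_x\}|\le|\Gamma_\Sigma(\sigma)|.
\]
For such an $x$, take $I$ from \eqref{eq:label}. By (F), the linked components of $\partial I$ are the boundaries of sets $I_j$ of diameter at most $K+2$, and $\one_I=\sum_j\one_{I_j}$ modulo $2$. So $x\in I_j$ for some $j$. Walking horizontally from $x$, we cross an edge of $\partial I_j$ that lies in $\Sigma$. Hence $\partial I_j\subset\Gamma_\Sigma(\sigma)$. Walking vertically from $x$, we cross an edge of $\partial I_j$ within distance $K+2$. These vertical edges are distinct for distinct $x$, which proves the claim.

If $|\{\sigma\ne s\}|>\theta N$, then at least $\theta L/2$ horizontal hyperplanes contain more than $\theta L^{d-1}/2$ sites with $\sigma_x\ne s_x$. Among them we can choose $k=\lceil10/\theta\rceil$ at mutual distance greater than $2K+4$. By the claim and Lemma~\ref{lem:peierls},
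\begin{equation}\label{eq:volume}
\mu\big[|\{\sigma\ne s\}|>\theta N\big]\le L^k\exp\big(-0.8\,\theta k\beta L^{d-1}\big)\le\me^{-5\beta L^{d-1}}.
\end{equation}
Together with \eqref{eq:area} for $u=2+\theta$, this gives \eqref{eq:rough1}.

Outside the event in \eqref{eq:volume} we have $|m(s)-m(\sigma)|\le2\theta$. By \eqref{eq:ES}, $\sigma\in\cN$ then forces $|\partial s|\ge1.99L^{d-1}$, and $|m(\sigma)|\le0.9$ forces $|\partial s|\ge0.3L^{d-1}$. So \eqref{eq:area} gives \eqref{eq:rough2}.

Finally, $\ln(\mu[m\ge0]/\mu[m\le0])$ has mean zero and is $2\beta\eps$-Lipschitz. Hence \eqref{eq:weights} follows from \eqref{eq:selfav} and the bound on $\mu[\cN]$.
\end{proof}

\subsection{Geometry of the saddle}
A balanced configuration of nearly minimal area is close to a slab. The slab may carry spikes, and we remove them at a gain in energy.

\begin{lem}\label{lem:surgery}
There is $\theta=\theta(d)\in(0,\frac1{100}]$ with the following property. Let $s$ be coarse, with $|m(s)|\le3\theta$ and $|\partial s|\le(2+\theta)L^{d-1}$. After a permutation of the coordinates, there are heights $z_\pm$, radii $r_\pm\in(2K,L/8]$ and a coarse set $A$ such that the following holds.
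\begin{enumerate}[label=(\roman*)]
\item The slabs $\{x:|x_d-z_\pm|\le r_\pm\}$ are at distance at least $L/30$, and their union contains $A$.
\item $s^A=\pm1$ on $\Pi(z_\pm)$.
\item Every edge of $\partial A$ belongs to $\partial s$ or leaves one of the slabs. At most a quarter of the edges of $\partial A$ leave a slab.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\delta_0\in(0,\frac1{10})$ be a small constant, to be chosen in Step 2.

\smallskip\noindent\emph{Step 1: Two nearly pure slabs.}
We first argue as in the Friedgut--Kalai--Naor theorem \cite{FKN02}. Write $s^{(i)}=s^{(\{i\})}$ and $g=\sum_is^{(i)}$. By \eqref{eq:ES}, $\sum_{|S|\ge2}\|s^{(S)}\|_2^2\le\theta/2+9\theta^2$, so $\|s-g\|_2^2\le2\theta$. Since $s^2=1$ and $|g|\le2d$, it follows that $\|g^2-1\|_2\le C\sqrt\theta$. For $i\ne j$, the $\{i,j\}$-component of $g^2$ is $2s^{(i)}s^{(j)}$. Hence $\|s^{(i)}\|_2\|s^{(j)}\|_2\le C\sqrt\theta$. As $\sum_i\|s^{(i)}\|_2^2\ge1-2\theta$, one coordinate, say the last, has $\|s^{(d)}\|_2^2\ge1-C\theta$.

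Let $u(z)\in[-1,1]$ be the average of $s$ over $\Pi(z)$. The mean of $u^2$ is at least $1-C\theta$, and the mean of $u$ is $m(s)$. So, for $\theta$ small in terms of $\delta_0$, each of the sets $Y_\pm=\{\pm u\ge1-\delta_0\}$ has at least $L/3$ elements.

The total variation of $u$ around the circle is at most $2|\partial s|/L^{d-1}\le4+2\theta$. Fix a point of $Y_-$, and take the shortest arc that contains $Y_+$ and avoids this point. If $u<1-4\delta_0$ somewhere on the arc, the total variation exceeds $2(2-2\delta_0)+6\delta_0=4+2\delta_0$. This is impossible for $\theta\le\delta_0$. Thus there are $L/3$ consecutive hyperplanes, each with at most $2\delta_0L^{d-1}$ minus sites. Let $z_+$ be the middle one, and define $z_-$ in the same way. The two arcs are disjoint, so slabs of radius at most $L/8$ around $z_\pm$ are at distance at least $L/30$.

\smallskip\noindent\emph{Step 2: Choice of the radius.}
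For $2K<r\le L/8$, let $A^{(r)}$ be the union of those components of $\{s=-1\}\cap\{|x_d-z_+|\le r\}$ that meet $\Pi(z_+)$. These sets increase with $r$. Let $\alpha_r$ be the number of sites of $A^{(r)}$ at the heights $z_+\pm r$. Exactly $\alpha_r$ edges of $\partial A^{(r)}$ leave the slab. The others belong to $\partial s$; let $e_r$ be their number.

Put $\gamma=(d-2)/(d-1)$. A subset of $(\Z/L\Z)^{d-1}$ with $a\le L^{d-1}/2$ sites has at least $ca^\gamma$ boundary edges \cite{BL91}. Therefore
\[
e_r\ge c\,y_r,\qquad y_r=\sum_{2K<j\le r}\alpha_j^\gamma.
\]
Suppose that $e_r<3\alpha_r$ for all admissible $r$. Then $\alpha_r>0$ and $\alpha_r\ge cy_r$, so $y_r-y_{r-1}\ge cy_r^\gamma$. By concavity,
\[
y_r^{1-\gamma}-y_{r-1}^{1-\gamma}\ge(1-\gamma)\,y_r^{-\gamma}(y_r-y_{r-1})\ge c.
\]
At $r=\lfloor L/8\rfloor$ this gives $\alpha_r\ge cL^{d-1}$. Since $\alpha_r\le4\delta_0L^{d-1}$, we reach a contradiction if $\delta_0$ is small.

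So some $r_+$ has $e_{r_+}\ge3\alpha_{r_+}$. Put $A_+=A^{(r_+)}$. Define $r_-$ and $A_-$ with the signs exchanged, and set $A=A_+\cup A_-$. Then (i)--(iii) hold.

\smallskip\noindent\emph{Step 3: The set $A$ is coarse.}
A component of $A_+$ is either a whole cluster of $s$ or joins $\Pi(z_+)$ to a face of the slab. In both cases it is large. The same holds for $A_-$.

A component of $\T\setminus A$ that contains a site outside the slabs contains a hyperplane, so it is large. Any other component $D$ lies in one slab, say the first, and is adjacent to $A_+$. So it contains a site with $s_x=1$. The cluster of $x$ does not meet $A_+$. It cannot leave the slab, since $D$ does not. Hence it is contained in $D$, and $D$ is large.
\end{proof}

\subsection{Insertion of pins}
Let $\zeta$ be a pinning of $\T$ with support $G$. Let $G^\circ$ be the set of $x\in G$ that have no pin of the opposite sign within distance $2K+2$. Call $x\in G^\circ$ a \emph{hole} of $\sigma$ if $\sigma_x=-\zeta_x$ and the cluster of $x$ is large. Let $H_\zeta(\sigma)$ be the set of holes.

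\begin{lem}\label{lem:insert}
There is a $6\beta\eps$-Lipschitz function $\Psi_\zeta$ with $\EE[\Psi_\zeta]\ge\Phi(\zeta)-8d\beta|G\setminus G^\circ|$ such that, for every field $h$ and every $H\subset G^\circ$,
\[
\mu_h[H_\zeta=H]\le\exp\big(-\Psi_\zeta(h)+8d\beta|H|\big).
\]
\end{lem}

\begin{proof}
Let $P$ and $M$ be the plus and minus pins in $G^\circ$. Let $V_+$ and $V_-$ be their $K$-neighbourhoods; these are disjoint and not adjacent. Let $\mu^\pm$ be $\mu$ conditioned on all spins outside $V_\pm$ being $\pm1$. For $P'\subset P$ and $M'\subset M$, put
\[
\Psi(P',M')=\ln\frac{\mu^+[P'^+]\,\mu^-[M'^-]}{\mu[P'^+\cap M'^-]},\qquad\Psi_\zeta=\Psi(P,M).
\]
The function $\Psi_\zeta$ is a signed sum of six logarithms of partition functions, so it is $6\beta\eps$-Lipschitz.

By symmetry, $\EE\ln\mu^-[M^-]$ is unchanged if both minus signs are replaced by plus signs. After this replacement, the FKG inequality shows that the numerator is at least $\mu[P^+]\,\mu[M^+|P^+]$. Hence $\EE[\Psi_\zeta]\ge\Phi(\zeta\one_{G^\circ})$, and Lemma~\ref{lem:Phi}~(i) gives the bound on the mean.

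Now let $P'=P\setminus H$ and $M'=M\setminus H$. Reveal the spins outside $V_+\cup V_-$. Inside $V_+$, reveal all sites that are joined by a path of minus spins to a minus spin on the outer boundary of $V_+$, together with their neighbours. Do the same in $V_-$ with the signs exchanged. The unrevealed sets $D_\pm\subset V_\pm$ carry conditionally independent Gibbs measures with $\pm$ boundary condition.

Let $E$ be the event that no site of $P'$ is revealed as minus and no site of $M'$ is revealed as plus. A site of $P'$ that is revealed as minus lies in a large cluster, and similarly for $M'$. So $\{H_\zeta=H\}\subset E$. On $E$, monotonicity in the domain shows that the conditional probability of $P'^+\cap M'^-$ is at least $\mu^+[P'^+]\,\mu^-[M'^-]$. Thus $\mu[E]\le\exp(-\Psi(P',M'))$.

Finally, by \eqref{eq:energy}, adding one site to $P'$ or $M'$ increases $\Psi$ by at most $8d\beta$.
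\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bottleneck}]
Since $2\tau\le4\beta$, \eqref{eq:rough1} allows us to restrict to the set $\cN'$ of those $\sigma\in\cN$ with $|\partial s|\le(2+\theta)L^{d-1}$ and $|\{\sigma\ne s\}|\le\theta N$. Fix a small rational $\rho>0$. To each $\sigma\in\cN'$ we associate a set $A$ and a pinning $\zeta$, making all choices by a fixed rule.

\smallskip\noindent\emph{Step 1: Removal of the spikes.}
Let $A$ be the set given by Lemma~\ref{lem:surgery} for $s=s(\sigma)$. At least three quarters of the edges of $\partial A$ lie in $\partial s\subset\partial\sigma$. Therefore $|\partial(s^A)|\le|\partial s|$ and
\begin{equation}\label{eq:gain}
w_h(\sigma)\le\me^{-\beta|\partial A|}\,w_{h^A}(\sigma^A).
\end{equation}

\smallskip\noindent\emph{Step 2: Choice of the pinning.}
Take $k$ with $\rho L/2<2^k\le\rho L$. Let $\bar s$ be the majority value of $s^A$ on the boxes of level $k$ defined in the appendix. By \eqref{eq:L1}, $\bar s$ and $s^A$ differ on at most $C\rho N$ sites. So for each $i<d$ some hyperplane $\Pi_i(w_i)$ contains at most $C\rho L^{d-1}$ of these sites. Let $\zeta=\pm1$ on $\Pi(z_\pm)$, and let $\zeta=\bar s$ on the rest of $\bigcup_{i<d}\Pi_i(w_i)$.

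The pinning $\zeta$ belongs to a deterministic family $\cZ$ of size $O(L^{d+1})$. A site of $G\setminus G^\circ$ is within distance $2K+2$ of a second hyperplane of $G$, or of a box face transversal to its own hyperplane. Hence $|G\setminus G^\circ|=O(KL^{d-2})$. By Corollary~\ref{cor:frame}, Lemma~\ref{lem:insert} and \eqref{eq:selfav}, almost surely
\begin{equation}\label{eq:Psi}
\min_{\zeta\in\cZ}\Psi_\zeta(h)\ge(2\tau-o(1))L^{d-1}.
\end{equation}

\smallskip\noindent\emph{Step 3: There are few holes.}
Let $x\in G^\circ$ satisfy $s^A_x=\zeta_x$, and suppose that $x$ is at distance more than $K+2$ from the four faces of the slabs. If $\sigma^A_x\ne\zeta_x$, then $\sigma_x\ne s_x$, and \eqref{eq:label} provides a set $I\ni x$. By Lemma~\ref{lem:surgery}~(iii), $\partial I$ is disjoint from $\partial A$. So $\partial I\subset\partial(\sigma^A)$, and the cluster of $x$ in $\sigma^A$ is small. Thus $x$ is not a hole of $\sigma^A$.

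This argument applies to every site of $G^\circ\cap\Pi(z_\pm)$, and to all but $C\rho L^{d-1}+O(KL^{d-2})$ other sites of $G^\circ$. Hence $|H_\zeta(\sigma^A)|\le C\rho L^{d-1}$. Summing Lemma~\ref{lem:insert} over all such sets of holes, we obtain for every field $h'$
\begin{equation}\label{eq:holes}
\mu_{h'}\big[|H_\zeta|\le C\rho L^{d-1}\big]\le\exp\big(-\Psi_\zeta(h')+\omega(\rho)L^{d-1}\big),\qquad\omega(\rho)=C\rho\Big(\beta+\ln\frac1\rho\Big).
\end{equation}

\smallskip\noindent\emph{Step 4: Summation.}
For fixed $A$, the map $\sigma\mapsto\sigma^A$ is injective. With $F_\zeta=\ln Z-\Psi_\zeta$, the estimates \eqref{eq:gain} and \eqref{eq:holes} give
\[
\mu_h[\cN']\le\frac1{Z(h)}\sum_{\zeta\in\cZ}\ \sum_{A\text{ coarse}}\exp\big(-\beta|\partial A|+F_\zeta(h^A)+\omega(\rho)L^{d-1}\big).
\]
A coarse set belongs to $\cA_n$ with $n=2|\partial A|+\lceil L^{d-5/4}\rceil$. By Lemma~\ref{lem:chain} and the Borel--Cantelli lemma, almost surely for large $L$,
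\[
F_\zeta(h^A)\le F_\zeta(h)+C\beta\eps|\partial A|+o(L^{d-1})\qquad\text{for all }\zeta\in\cZ\text{ and all coarse }A.
\]
By \eqref{eq:count}, there are at most $2\me^{Cj}$ coarse sets with $|\partial A|=j$. So $\sum_A\exp(-\beta(1-C\eps)|\partial A|)\le4$ for $\beta_0$ large and $\eps_0$ small, independently of $\rho$. Using \eqref{eq:Psi}, we conclude that
\[
\mu_h[\cN']\le\exp\big(-(2\tau-\omega(\rho)-o(1))L^{d-1}\big).
\]
It remains to let $\rho\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}~(ii)]
Proposition~\ref{prop:bottleneck}, \eqref{eq:test} and \eqref{eq:weights} give $\liminf L^{1-d}\ln\CPI\ge2\tau$. Part (i) and \eqref{eq:standard} then give the three limits. Using \eqref{eq:rough2} in \eqref{eq:test} shows that the limit is at least $3.9\beta$, so $\tau\ge1.95\beta$.
\end{proof}

\section{Sharp Poincar\'e and logarithmic Sobolev constants}\label{sec:sharp}

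All statements in this section hold almost surely for large $L$.

\subsection{Local Poincar\'e inequality}
We show that the barrier within each phase is smaller than $2\tau$.

\begin{prop}\label{prop:local}
With $\Cloc=\exp(3.4\beta L^{d-1})$, we have $\Var_{\nu_\pm}[f]\le\Cloc\,\cE(f)$ for all $f$.
\end{prop}

\begin{proof}
We treat $\nu_+$; the other case is the same. We verify the criterion of Proposition~\ref{prop:mazya}. Capacities increase with the sets, so it suffices to consider disjoint nonempty $A,B\subset\cS_+$ with $\mu[B]\ge\pi_+/2$. Let $a$ and $b$ be their canonical samplers.

By \eqref{eq:rough2} and \eqref{eq:weights}, $m(X^b)>0.9$ with probability at least $\frac34$. Since $m(X^a)\ge0$, the two outputs then differ on at most $0.55N$ sites. In that case some height $z$ is \emph{good}, meaning that they differ on at most $0.55L^{d-1}$ sites of $\Pi(z)$.

For each height $z$, list the sites of $\T$ hyperplane by hyperplane, beginning with $\Pi(z)$ and moving upwards, and lexicographically within each hyperplane. Let $S_{z,t}$ consist of the first $t$ sites. Every edge of $\partial S_{z,t}$ has an endpoint in the union $\Sigma$ of $\Pi(z)$ and the hyperplane of the $t$-th site. Apart from the edges between $\Pi(z-1)$ and $\Pi(z)$, there are at most $L^{d-1}+O(L^{d-2})$ edges in $\partial S_{z,t}$.

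Let $r=r_{z,t}$ equal $b$ on $S_{z,t}$ and $a$ elsewhere, and let $r'$ be the opposite choice. Let $Y$ be the number of edges $xx'\in\partial S_{z,t}$ with $X^a_x=X^a_{x'}\ne X^b_x=X^b_{x'}$. If $z$ is good, then $Y\le1.6L^{d-1}$. By Lemma~\ref{lem:sampler}~(iii),
\[
R(r)\,R(r')\le\frac{\me^{4\beta Y}}{\mu[A]\,\mu[B]}.
\]

Each edge counted by $Y$ belongs to $\Gamma_\Sigma(X^{r'})$. We apply \eqref{eq:lower} with $y=4LN$ and $g=\exp((2-\delta)\beta|\Gamma_\Sigma|)$, and use Lemma~\ref{lem:peierls}. With probability at least $\frac34$, for all $z$ and all $1\le t\le N$,
\[
R(r')\ge y^{-1}\exp\big((2-\delta)\beta Y-2\delta\beta L^{d-1}\big).
\]
So, with probability at least $\frac12$, there is a height $z$ such that
\[
R(r_{z,t})\le y':=\frac{y\exp(3.3\beta L^{d-1})}{\mu[A]\,\mu[B]}\qquad\text{for all }1\le t\le N.
\]

As $t$ goes from $0$ to $N$, the output of $r_{z,t}$ moves from $A$ to $B$, changing at most one spin per step. Let $f|_A=1$ and $f|_B=0$. We argue as after \eqref{eq:path} and sum over all $z$. This gives $\frac12\le LN^2y'\cdot2\me^{b_*}\cE(f)$. By \eqref{eq:weights}, it follows that
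\[
\nu_+[A]\le\exp\big((3.3\beta+o(1))L^{d-1}\big)\capa(A,B),
\]
uniformly in $A$ and $B$. Proposition~\ref{prop:mazya} completes the proof.
\end{proof}

\subsection{Reduction to two states}
By Theorem~\ref{thm:main}, $\CPI\ge\exp(3.8\beta L^{d-1})$. Hence
\begin{equation}\label{eq:scales}
\Cloc\le\varrho^4\CPI,\qquad t_0\le\varrho^3\CPI,\qquad t_0=\Cloc/\varrho,\qquad\pi_\pm\ge\varrho^{o(1)}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}~(i)]
Let $0<\lambda_1\le\lambda_2\le\dots$ be the nonzero eigenvalues of minus the generator, so that $\lambda_1=1/\CPI$. If $f$ has mean zero under both $\nu_+$ and $\nu_-$, then $\|f\|_{\ell^2(\mu)}^2\le\Cloc\cE(f)$ by Proposition~\ref{prop:local}. The min--max principle gives $\lambda_2\ge1/\Cloc$.

Let $\chi=(\one_{\cS_+}-\pi_+)/\sqrt{\pi_+\pi_-}$. Let $\varphi$ be a normalized eigenfunction for $\lambda_1$ with $\langle\varphi,\chi\rangle_\mu\ge0$. Then
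\[
\|\varphi-\langle\varphi,\chi\rangle_\mu\chi\|_{\ell^2(\mu)}^2=\sum_\pm\pi_\pm\Var_{\nu_\pm}[\varphi]\le\Cloc\lambda_1\le\varrho^4.
\]
So $\langle\varphi,\chi\rangle_\mu\ge1-\varrho^4$ and $\|\varphi-\chi\|_{\ell^2(\mu)}\le2\varrho^2$. For $t\ge t_0$, the density of $\mathrm P_\sigma[\sigma(t)\in\cdot\,]$ with respect to $\mu$ is
\begin{equation}\label{eq:density}
1+\me^{-\lambda_1t}\varphi(\sigma)\,\varphi,
\end{equation}
up to an error of $\ell^2(\mu)$-norm at most $\me^{-1/\varrho}\mu_*^{-1/2}\le\me^{-N^2}$.

By \eqref{eq:test}, \eqref{eq:rough2} and \eqref{eq:scales},
\begin{equation}\label{eq:leak}
\mathrm P_\mu[\sigma(0)\in\cS_\pm,\ \sigma(t_0)\in\cS_\mp]\le t_0\,\cE(\one_{\cS_+})\le\varrho^3\pi_+\pi_-.
\end{equation}
The set $\cS_+$ is increasing and the dynamics is attractive. Hence
\begin{equation}\label{eq:extreme}
\mathrm P_{\one}[\sigma(t_0)\in\cS_+]\ge\mathrm P_{\nu_+}[\sigma(t_0)\in\cS_+]\ge1-\varrho^3\pi_-.
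\end{equation}
Integrating \eqref{eq:density} over $\cS_+$ at time $t_0$ and comparing with \eqref{eq:extreme}, we find
\[
\varphi(\one)=\sqrt{\pi_-/\pi_+}\,\big(1+O(\varrho^3)\big).
\]
The measure $\me^{-\lambda_1t}\nu_++(1-\me^{-\lambda_1t})\mu$ has density $1+\me^{-\lambda_1t}\sqrt{\pi_-/\pi_+}\,\chi$. This differs from \eqref{eq:density} with $\sigma=\one$ by $O(\varrho^2/\sqrt{\pi_+})=o(\varrho)$ in $\ell^2(\mu)$. The claim for $\one$ follows, and the proof for $-\one$ is the same.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}~(ii)]
By \eqref{eq:extreme} and its analogue for $-\one$, we have $\pm\one\in\cM_\pm$. By \eqref{eq:leak} and Markov's inequality, $\nu_\pm[\cM_\pm]\ge1-\varrho^2$.

\smallskip\noindent\emph{Poincar\'e constant.}
If $f=1$ on $\cM_+$ and $f=0$ on $\cM_-$, then $\Var_\mu[f]\ge\mu[\cM_+]\mu[\cM_-]$. So $\capa(\cM_+,\cM_-)\ge(1-\varrho^2)^2\lambda_1\pi_+\pi_-$.

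Conversely, let $g(\sigma)=\mathrm P_\sigma[\sigma(t_0)\in\cS_+]$. All eigenvalues are at most $2N$, so the spectral expansion gives
\[
\cE(g)\le\lambda_1\pi_+\pi_-+2N\me^{-2/\varrho}=\lambda_1\pi_+\pi_-(1+o(\varrho)),
\]
where the last step uses Theorem~\ref{thm:main}~(i). The function $(g-\varrho)/(1-2\varrho)$, truncated to $[0,1]$, equals $1$ on $\cM_+$ and $0$ on $\cM_-$. This proves the first formula in \eqref{eq:sharp}.

\smallskip\noindent\emph{Logarithmic Sobolev constant.}
We split the variance and the entropy as in \cite{MS14,SS19}. Write $\Lambda=\Lambda(\pi_+,\pi_-)\le1$ and
\[
\cR=\sup_f\frac{(\Mean_{\nu_+}[f]-\Mean_{\nu_-}[f])^2}{\cE(f)}.
\]
The decomposition of the variance over $\cS_\pm$ gives $\pi_+\pi_-\cR\le\CPI\le\pi_+\pi_-\cR+\Cloc$. Hence $\pi_+\pi_-\cR=\CPI(1+O(\varrho^4))$.

For the upper bound we may assume $f\ge0$. Put $g_\pm=\Mean_{\nu_\pm}[f^2]^{1/2}$. The two-point logarithmic Sobolev inequality \cite{DSC96} gives
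\[
\Ent_\mu[f^2]\le\sum_\pm\pi_\pm\Ent_{\nu_\pm}[f^2]+\frac{\pi_+\pi_-}{\Lambda}(g_+-g_-)^2.
\]
By Rothaus' lemma \cite[Lemma~5.1.4]{BGL14},
\[
\Ent_{\nu_\pm}[f^2]\le\big(2+\ln(1/\mu_*)\big)\Var_{\nu_\pm}[f]\le N^2\Cloc\,\cE(f).
\]
Moreover, $0\le g_\pm-\Mean_{\nu_\pm}[f]\le\Var_{\nu_\pm}[f]^{1/2}$. Therefore
\[
\CLSI\le N^2\Cloc+\frac{\pi_+\pi_-}{\Lambda}\big(\sqrt\cR+\sqrt{\Cloc}\big)^2\le\frac{\CPI}{\Lambda}\big(1+O(\varrho^2)\big).
\]

If $\pi_+=\pi_-$, the lower bound is contained in \eqref{eq:standard}. Otherwise, take an optimizer $f$ for $\cR$. After an affine change we may assume that $\Mean_{\nu_\pm}[f]=\sqrt{\pi_\mp/\pi_\pm}$. Then $\cE(f)=(\pi_+-\pi_-)^2/(\pi_+\pi_-\cR)$. The function $\psi$ that equals $\ln(\pi_\mp/\pi_\pm)$ on $\cS_\pm$ satisfies $\Mean_\mu[\me^\psi]=1$. By the variational formula for the entropy and Proposition~\ref{prop:local},
\[
\Ent_\mu[f^2]\ge\Mean_\mu[f^2\psi]\ge\frac{(\pi_+-\pi_-)^2-|\pi_+-\pi_-|\,\Cloc\,\cE(f)}{\Lambda}.
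\]
Thus $\CLSI\ge(\pi_+\pi_-\cR-\Cloc)/\Lambda$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ratio}]
Let $F=\ln(\pi_+/\pi_-)$. Then $1/\Lambda(\pi_+,\pi_-)=F\coth(F/2)$ lies between $|F|$ and $|F|+2$. By \eqref{eq:sharp}, it suffices to show that $|F|$ is of order $\sqrt N$ in probability. By Lemma~\ref{lem:rough}, $F$ differs by $o(1)$ from the centred Lipschitz function $\ln(\mu[m\ge0]/\mu[m\le0])$. So $F/\sqrt N$ is tight by Lemma~\ref{lem:conc}.

Write $h=h^\perp+\xi N^{-1/2}\one$, where $\xi$ is standard Gaussian and independent of $h^\perp$. Then
\[
\partial_\xi F=\beta\eps\sqrt N\,\big(\Mean_{\nu_+}[m]-\Mean_{\nu_-}[m]\big)\ge0.
\]
By Lemma~\ref{lem:rough}, this derivative is at least $\beta\eps\sqrt N$ with probability tending to one. For fixed $h^\perp$, the set of $\xi$ on which this holds and $|F|\le u\beta\eps\sqrt N$ has length at most $2u$. Hence $\PP[|F|\le u\beta\eps\sqrt N]\le u+o(1)$.
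\end{proof}

\appendix
\section{Sign changes of the field}

\begin{lem}\label{lem:conc}
If $F$ is an $a$-Lipschitz function of $n$ of the variables $h_x$, then $\PP[|F-\EE F|>t]\le2\exp(-t^2/(4a^2n))$.
\end{lem}

\begin{proof}
Let $h_x'$ be an independent copy of $h_x$. By Jensen's inequality and symmetrization, each martingale increment of $F$ has conditional Laplace transform at most $\EE\cosh(\lambda a(h_x-h_x'))\le\me^{\lambda^2a^2}$. Chernoff's bound gives the claim.
\end{proof}

For $0\le k\le k_*=\lfloor\log_2L\rfloor$, cut $\Z/L\Z$ into intervals starting at $0,2^k,\dots,(\lfloor L/2^k\rfloor-1)2^k$. Their products are the \emph{boxes of level $k$}. These partitions are nested, and the sides lie in $[2^k,2^{k+1})$. For $A\subset\T$, let $A_k$ be the union of the boxes of level $k$ in which $A$ has density greater than $\frac12$.

Let $Q$ be such a box, or a union of two that share a face. By the $\ell^1$ Poincar\'e inequality, $\min\{|A\cap Q|,|Q\setminus A|\}$ is at most $C2^k$ times the number of edges of $\partial A$ inside $Q$. Consequently,
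\begin{equation}\label{eq:L1}
|A\,\triangle\,A_k|\le C2^k|\partial A|.
\end{equation}
Call two boxes of level $k$ a \emph{boundary pair} if they share a face and exactly one of them lies in $A_k$. By the same inequality, each boundary pair contains at least $c2^{k(d-1)}$ edges of $\partial A$.

Let $\cA_n$ be the class of sets $A\subset\T$ with the following property: the endpoints of $\partial A$ lie in a set $\cC$ of at most $n$ sites, and every $\ell^\infty$-connected component of $\cC$ has at least $K$ sites. The next lemma adapts the multiscale argument of \cite{Ch83,FFS84}, in the form used in \cite{DZ24}, to boundaries with many components.

\begin{lem}\label{lem:chain}
Let $F$ be an $a$-Lipschitz function of $(h_x)_{x\in\T}$, and let $L\ge L_0(d)$. With probability at least $1-\exp(-L^{1/5})$,
\[
|F(h^A)-F(h)|\le Can\qquad\text{for all }n\ge L^{d-5/4}\text{ and all }A\in\cA_n.
\]
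\end{lem}

\begin{proof}
We may assume $a>0$ and $n\le N$.

\smallskip\noindent\emph{Step 1: Entropy.}
Put $n_k=n2^{-k(d-1)}$. We claim that, as $A$ ranges over $\cA_n$, the set $A_k$ takes at most $2\exp(C(k+1)n_k)$ values. Since $|\partial A|\le2dn$, there are at most $Cn_k$ boundary pairs, and they determine $A_k$ up to complementation.

If $2^{k(d-1)}>L^{1/4}$, then $\ln N\le Ck$. The trivial bound $2(dN+1)^{Cn_k}$ then proves the claim.

Otherwise let $k'=k(d-1)$, so that $2^{k'}\le L^{1/4}\le K$. A component of $\cC$ with $j\ge K$ sites meets at most $Cj2^{-k'}$ boxes of level $k'$, and these form a connected family. So $\cC$ meets at most $Cn_k$ such boxes. There are at most $(N+1)^{n/K}\le\me^{Cn_k}$ ways to choose a root in each component. Hence there are at most $\me^{Cn_k}$ choices for the family of boxes of level $k'$ that meet $\cC$. Every boundary pair meets $\cC$. Given the family, the boundary pairs therefore form a subset of size at most $Cn_k$ of a set of size at most $C2^{dk'}n_k$. This proves the claim.

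\smallskip\noindent\emph{Step 2: Chaining.}
Let $D,D'\subset\T$, and condition on the field outside $D\triangle D'$. By symmetry, $F(h^D)-F(h^{D'})$ has conditional mean zero, and it is $2a$-Lipschitz. By Lemma~\ref{lem:conc},
\begin{equation}\label{eq:increment}
\PP\big[|F(h^D)-F(h^{D'})|>t\big]\le2\exp\Big(-\frac{t^2}{16a^2|D\triangle D'|}\Big).
\end{equation}
We apply this to the pairs $(A_k,A_{k+1})$, with $t=C_1an2^{-k/4}$. By \eqref{eq:L1}, $|A_k\triangle A_{k+1}|\le C2^kn$. By Step 1, and since $d\ge3$, there are at most $4\exp(Cn2^{-3k/2})$ such pairs. If $C_1$ is large, the probability that some pair violates the bound is at most
\[
8\exp\big(-n2^{-3k/2}\big)\le8\exp\big(-L^{1/4}\big).
\]
Finally, $A_0=A$, and $A_{k_*}$ is either $\emptyset$ or $\T$. By \eqref{eq:increment}, $|F(-h)-F(h)|\le aL^{d-5/4}$ except with probability $2\exp(-L^{1/2}/16)$. A union bound over $n$ and $k$, and summation of the increments over $k$, complete the proof.
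\end{proof}

\end{document}
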